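\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,indentfirst}

\providecommand{\ve}{\varepsilon}
\providecommand{\R}{\mathbb R}
\providecommand{\cE}{\mathcal E}
\providecommand{\cL}{\mathcal L}
\providecommand{\cD}{\mathcal D}
\providecommand{\lb}{\lambda}
\providecommand{\sm}{\sigma}
\providecommand{\gm}{\gamma}
\providecommand{\dt}{\delta}
\providecommand{\tht}{\theta}
\providecommand{\kp}{\kappa}
\providecommand{\area}{\operatorname{area}}
\providecommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Elliptic equations with a small parameter inside an ergodic component,
and conductivity in a strong magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation
$$\left(\dfrac1\ve L_0+L_1\right)u^\ve=f$$
on a closed surface, where $L_0$ is an area-preserving vector field with a multivalued Hamiltonian. The averaging principle contracts each ergodic component to a vertex of a graph and sees only the mean of $f$ there. We find the order of the response to data with zero mean. For almost every flow and every self-adjoint elliptic $L_1$, the energy norm of $u^\ve$ is $\ve^{(2-\lb_j)/3+o(1)}$ and the effective diffusivity has eigenvalues $\ve^{(1-2\lb_j)/3+o(1)}$, where $\lb_j$ are the Kontsevich--Zorich exponents. We then treat the chaotic case of Novikov's problem, for Fermi surfaces of any genus, under a condition of Roth type. We prove that all arcs of length $T$ fit in translates of one convex set of area $T^{1+o(1)}$. We deduce that the transverse conductivity in a magnetic field $B$ has determinant $B^{-2+o(1)}$ and obeys the power laws predicted by Maltsev.
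\end{abstract}

\section{Introduction}

Let $M$ be a closed connected oriented surface with a smooth area form $dm$, and let $\eta$ be a smooth closed $1$-form on $M$. Define a vector field $b$ by $dm(b,\cdot)=\eta$ and put
$$L_0u=b\cdot\nabla u\ ,\qquad L_1u=\dfrac12\nabla\cdot(a\nabla u)\ ,$$
where $a$ is smooth, symmetric and positive definite. We are concerned with the problem
$$\left(\dfrac1\ve L_0+L_1\right)u^\ve=f\ ,\qquad \int_Mu^\ve\,dm=0\ ,\qquad \ve\downarrow0\ . \eqno(1.1)$$

When $\eta=dH$, the limit is described by an ordinary differential equation on the graph of level components of $H$ (see \cite{FW}). When $\eta$ is not exact, the flow can have ergodic components of positive area. Dolgopyat and Koralov \cite{DK1}, \cite{DK2} proved that such a component becomes one vertex of the graph, at which the limiting process is delayed. Freidlin and Hu \cite{FH} obtained the same picture for the Neumann problem with a degenerate second order operator $L_0$.

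In these results only the mean of $f$ over an ergodic component survives. If all the means vanish, the limit is zero. But this is exactly the situation in which (1.1) defines a transport coefficient, and the coefficient is then the energy of $u^\ve$. There are two classical instances.

The first is the effective diffusivity of the process with generator $L_0+\ve L_1$. Its order is $\ve^{1/2}$ for cellular flows, and $\ve^{-1}$ along and $\ve$ across open channels (\cite{FP}, \cite{Ko}). On an ergodic component of genus $g\geq2$ the unperturbed ergodic integrals grow like powers $T^{\lb_j}$, as discovered by Zorich \cite{Z2} and Forni \cite{Fo}; see also \cite{AV}, \cite{Bu}. We show how these exponents enter the elliptic problem.

The second is the kinetic equation for electrons in a metal. Here $M$ is the Fermi surface, $1/\ve$ is the strength $B$ of the magnetic field, and the orbits are plane sections of a triply periodic surface. Lifshitz, Azbel and Kaganov \cite{LAK} showed that the conductivity for large $B$ depends on whether the sections are closed or run along straight strips. Novikov \cite{No} asked for all the possibilities, and Dynnikov \cite{Dy} constructed chaotic sections, which lie in no strip. Using a scaling argument for Dynnikov's example, Maltsev \cite{Ma} predicted transverse conductivities $B^{2\alpha-2}$ and $B^{2\alpha'-2}$ with $\alpha+\alpha'=1$; see also \cite{MN}. Avila, Hubert and Skripchenko \cite{AHS} proved that the diffusion rate $\alpha$ lies strictly between $1/2$ and $1$ for typical chaotic sections of a particular surface of genus three. These examples come with an explicit renormalization algorithm.

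We prove the predicted law for Fermi surfaces of arbitrary genus and for general collision operators, assuming a Diophantine condition on the flow. The relation $\alpha+\alpha'=1$ is obtained without any renormalization algorithm, by counting crossings of translated orbits. For collisions described by a diffusion on the Fermi surface we obtain different exponents with the same determinant.

Section 2 contains the assumptions and the theorems. They are proved in Section 3 with the help of six lemmas, which are proved in Section 4.

\section{Main results}

We begin with the assumptions. The set $\Sigma$ of zeros of $\eta$ is finite and non-empty. Near each zero $\eta=dH$, where $H$ is real analytic in suitable smooth coordinates. This holds, in particular, for Morse forms. Let $S_t$ be the flow of $b$, and let $\Gamma$ be the finite graph formed by $\Sigma$ and the orbits tending to $\Sigma$ in both directions. By Maier's theorem \cite{Mai}, each component of $M\setminus\Gamma$ is either an annulus of closed orbits, or a domain $\cE$ in which every half-orbit not tending to $\Sigma$ is dense. We call the latter domains ergodic components.

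Choose a smooth closed transversal in each ergodic component, and let $I$ be the union of these circles, with the coordinate $dx=\eta$. Let $R:I\to I$ be the return map and $r$ the return time. Multiplying $dm$ by a constant, we assume $r\geq2$. In the coordinates $(x,t)\mapsto S_tx$ we have $dm=dx\,dt$. Let $D$ and $D^+$ be the finite sets of points of $I$ whose forward, respectively backward, orbits tend to $\Sigma$ without meeting $I$ again. The map $R$ translates the arcs of $I\setminus D$ onto the arcs of $I\setminus D^+$. Unless they are named explicitly, the orbits through $D\cup D^+$ are disregarded.

We call the flow \textit{Diophantine} if, for every $\kp>0$ and all sufficiently small $\rho$:

(D1) two visits of an orbit of $R$ to the $\rho$-neighborhood of $D$, or to one arc of length $\rho$, are at least $\rho^{-1+\kp}$ steps apart;

(D2) an orbit segment of $\rho^{-1-\kp}$ steps meets every arc of length $\rho$ of its circle.

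This is the growth part of the Roth type condition of \cite{MMY}; see \cite{Kim}. It holds for almost every Morse form (Lemma 4.3). It also holds for the invariant foliations of pseudo-Anosov maps, such as the Arnoux--Yoccoz foliation, which occurs in Novikov's problem \cite{DHS}.

We allow two kinds of operators $L_1$. In the case $s=1$ it is the elliptic operator of Section 1, and $\|u\|_{(1)}=\|\nabla u\|_{L^2}$. In the case $s=0$ we put $\|u\|_{(0)}=\min_c\|u-c\|_{L^2}$, and $L_1$ is any bounded self-adjoint operator in the real space $L^2(M)$ with $L_11=0$ and $-\langle L_1u,u\rangle\geq\text{const}\,\|u\|_{(0)}^2$. In both cases the form $Q(u,w)=-\langle L_1u,w\rangle$ defines a seminorm equivalent to $\|\cdot\|_{(s)}$, and (1.1) has a unique solution if $\int f\,dm=0$.

A function $f$ is \textit{admissible} if $f=\tht(b)$ for a smooth $1$-form $\tht$ with the following properties: $\tht$ is closed outside a compact subset of the union of the ergodic components; its integral over every closed orbit and every closed curve in $\Gamma$ is zero; and $\int_\cE f\,dm=0$ for each $\cE$. For instance, every $f\in C_0^\infty(\cE)$ with zero mean is admissible. Put
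$$F(x)=\int_0^{r(x)}f(S_tx)\,dt\ ,\qquad F_n=\sum_{k=0}^{n-1}F\circ R^k\ .$$
If $J$ consists of one arc of each circle and $q(x)$ is the number of steps of the first return of $x$ to $J$, we set
$$\Lambda_f(J)=\sup_{x\in J}|F_{q(x)}(x)|\ ,\qquad \Lambda_f^*(T)=\sup_{n\leq T}\ \sup_{x\in I}|F_n(x)|\ .$$

We now state the results. The first one compares the solution of (1.1) with these deterministic quantities. We write $A\preceq A'$ if $A\leq\ve^{-\kp}A'$ for every $\kp>0$ and all sufficiently small $\ve$.

\

\textbf{Theorem 2.1.} \textit{Let the flow be Diophantine and $f$ be admissible. Let $T=\ve^{-1/(1+2s)}$, and let the arcs of $J$ have lengths $T^{-1+o(1)}$. Then
$$\Lambda_f(J)\preceq T^{1+s}\|u^\ve\|_{(s)}+\beta\ ,\qquad T^{1+s}\|u^\ve\|_{(s)}\preceq\Lambda^*_f(T)+1\ , \eqno(2.1)$$
where $\beta=1/T$ if $\tht$ is closed and $\beta=1$ otherwise. The bounds are uniform for $\tht$ in a bounded subset of a finite-dimensional space.}

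\

Let $s=1$, and let $\tht$ be closed with $\tht(b)$ admissible. Let $U$ be the multivalued function such that $dU-\tht$ is exact and $(L_0+\ve L_1)U=0$. The effective diffusivity is
$$\mathbf D_\ve(\tht)=\dfrac{\ve}{m(M)}\int_Ma\nabla U\cdot\nabla U\,dm\ .$$
It is the asymptotic variance, per unit time, of the integral of $\tht$ along the process with generator $L_0+\ve L_1$. It depends only on the cohomology class of $\tht$.

For an ergodic component $\cE$ of genus $g$, let $1=\lb_1>\dots>\lb_g>0$ and $\lb_{2g+1-j}=-\lb_j$ be its Kontsevich--Zorich exponents; the definition is recalled before Lemma 4.3. Let $W(\cE)\subset H^1(M,\R)$ be the space of classes of closed forms with compact support in $\cE$ and with $\int\tht(b)\,dm=0$.

\

\textbf{Theorem 2.2.} \textit{Let $s=1$. There is a Lebesgue null set in $H^1(M,\Sigma;\R)$ such that the following holds for every Morse form $\eta$ with zero set $\Sigma$ whose class is outside this set, for all $dm$ and $a$, and for every ergodic component $\cE$.}

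\textit{(a) There are independent linear functionals $\cD_2,\dots,\cD_g$ on the functions $f\in C^\infty_0(\cE)$ with zero mean such that
$$\|\nabla u^\ve\|_{L^2}=\ve^{(2-\lb_j)/3+o(1)}\ ,$$
where $j$ is the first index with $\cD_jf\neq0$. If there is no such index, then $\|\nabla u^\ve\|_{L^2}\preceq\ve^{2/3}$.}

\textit{(b) The eigenvalues of the quadratic form $\mathbf D_\ve$ on $W(\cE)$, with respect to any fixed scalar product, are
$$\ve^{(1-2\lb_j)/3+o(1)}\ ,\qquad j=2,\dots,2g\ .$$}

\

For example, take a typical flow with two simple saddles and no other zeros on a surface of genus two. Then $\lb_2=1/2$ by \cite{Ba}. The three eigenvalues are $\ve^{o(1)}$, $\ve^{2/3+o(1)}$ and $\ve^{1+o(1)}$. So the largest one is not suppressed by any power of $\ve$, although the flow has zero entropy.

We turn to metals. Let $\mathbb L\subset\R^3$ be a lattice, $E(p)$ a smooth $\mathbb L$-periodic function, and $M\subset\R^3/\mathbb L$ a connected regular level surface of $E$. Let $\widehat M\subset\R^3$ be its preimage. The magnetic field is directed along the $p_3$ axis. We take $dm=dS/|\nabla E|$ and $\eta=dp_3$, so that $b=(\partial_2E,-\partial_1E,0)$ for a suitable orientation. The lifted orbits lie in horizontal planes. We keep the above assumption on the zeros of $\eta$.

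The section is called \textit{chaotic} if $\mathbb L$ has no non-zero horizontal vector and some lifted orbit is contained in no straight strip. Let $P_T\subset\R^2$ be the convex hull of all vectors $p-p'$, where $p$ and $p'$ are joined by an arc of length at most $T$ of a lifted orbit of an ergodic component. Let $\Delta(T)$ be the diameter of $P_T$.

\

\textbf{Theorem 2.3.} \textit{For a chaotic Diophantine section of a surface of any genus,
$$\area(P_T)=T^{1+o(1)}\ ,\qquad T\to\infty\ .$$}

\

Thus the length and the width of $P_T$ have exponents with sum one. The transverse conductivity is the matrix
$$\sm_{ij}(B)=\int_M\partial_iE\ u_j\,dm\ ,\qquad (BL_0+L_1)u_j=-\partial_jE\ ,\qquad i,j=1,2\ .$$
The case $s=0$ describes scattering by impurities and includes the relaxation time approximation. The case $s=1$ describes scattering through small angles. Let $\sm_+\geq\sm_-$ be the eigenvalues of the symmetric part of $\sm$.

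\

\textbf{Theorem 2.4.} \textit{Let the section be chaotic and Diophantine, and let $T=B^{1/(1+2s)}$. Then, as $B\to\infty$,
$$\sm_\pm=B^{-1+o(1)}\left(\dfrac{\Delta(T)^2}{T}\right)^{\pm1}\ ,\qquad|\sm_{12}-\sm_{21}|\leq B^{-1+o(1)}\ . \eqno(2.2)$$
In particular, both $\sm_+\sm_-$ and $\det\sm$ equal $B^{-2+o(1)}$, and the eigenvalues of the symmetric part of $\sm^{-1}$ have geometric mean $B^{1+o(1)}$.}

\

If $\Delta(T)=T^{\alpha+o(1)}$ and $s=0$, then (2.2) gives Maltsev's laws $B^{2\alpha-2}$ and $B^{-2\alpha}$. For $s=1$ it gives $B^{-1\pm(2\alpha-1)/3}$. Our theorems determine exponents and not prefactors. We do not know whether the Diophantine condition can be removed from Theorems 2.3 and 2.4.

\section{Proof of Theorems 2.1--2.4}

The reason for Theorem 2.1 in the case $s=1$ is as follows. An arc of length $1/T$ travels for about $T$ steps before a saddle cuts it, and by then its images fill the component. The noise moves a particle across the arc in time $T^{-2}/\ve$. The two times agree when $T=\ve^{-1/3}$, a scale familiar from enhanced dissipation (compare \cite{BCM}). So the particle follows first return loops of length $T$ in a random order.

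Let us fix the notation. Take a small $\kp>0$ and put
$$K=T^\kp\ ,\qquad\ell=K^{-5}T^{-1}\ ,\qquad N=\lfloor T\rfloor\ .$$
We write $A\lesssim A'$ if $A\leq K^CA'$ for large $T$, with $C$ independent of $\kp$, and $A\approx A'$ for two-sided bounds. Since $\kp$ is arbitrary, it is enough to prove the theorems with $\lesssim$. For large $T$ and $T^{-2}\leq\rho\leq C$, the numbers of steps in (D1) and (D2) may be replaced by $1/(K\rho)$ and $K/\rho$. We shall use two consequences.

First, for every $x$ at least one of the sets
$$\{R^kx:0\leq k\leq K^3T\}\ ,\qquad\{R^{-k}x:1\leq k\leq K^3T\} \eqno(3.1)$$
avoids the $8\ell$-neighborhood of $D$. We call the corresponding direction of time \textit{free}. In this direction the $8\ell$-neighborhood of $x$ moves by translations, and $x$ visits the middle third of the arc of $J$ on its circle.

Second, let $I=J_0\supset J_1\supset\dots\supset J_{k_*}$ be nested, where $k_*\lesssim1$, consecutive arcs have ratios of lengths $\lesssim1$, and the last arcs have lengths $\approx1/T$. Then
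$$\begin{array}{c}\text{an orbit segment of $\lesssim T$ steps is a concatenation}\\ \text{of $\lesssim1$ first return segments of the sets $J_k$.}\end{array} \eqno(3.2)$$
Indeed, cut the segment at its visits to the smallest $J_k$ that it meets, and do the same with the two end pieces. The whole segment visits $J_{k_*}$ only $\lesssim1$ times, and a piece avoiding $J_{k+1}$ visits $J_k$ only $\lesssim1$ times.

\

\textbf{Proof of Theorem 2.1.} Put $u=u^\ve/\ve$ and $e=T^{-s}\|u\|_{(s)}=T^{1+s}\|u^\ve\|_{(s)}$. Then $L_0u=f-\ve L_1u$, and the first inequality in (2.1) is Lemma 4.1(a).

Let $\cL=\Lambda_f^*(T)+1$. Lemma 4.2 provides a Lipschitz function $w$ such that
$$L_0w=f+h\ ,\qquad\|w\|_{(s)}\lesssim T^s\cL\ ,\qquad|h|\lesssim\cL/T\ . \eqno(3.3)$$
Here $h(S_tx)=\mathsf k(x)$ for $x\in I$, $0\leq t\leq1$, the function $h$ vanishes elsewhere, and $\mathsf k$ has zero mean on each circle. The function $\chi=u-w$ satisfies
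$$L_0\chi=-h-\ve L_1u\ . \eqno(3.4)$$
Lemma 4.1(b), applied to $\chi$, gives
$$\left|\int_I\mathsf k'(x)\int_0^1\chi(S_tx)\,dt\,dx\right|\lesssim\|\mathsf k'\|_\infty(e+\cL) \eqno(3.5)$$
for every $\mathsf k'$ with zero mean on each circle. Multiplying (3.4) by $\chi$ and using the skew-symmetry of $L_0$, we get
$$\ve Q(u,u)=\ve Q(u,w)+\langle h,\chi\rangle\ .$$
Since $\ve T=T^{-2s}$, this yields $e^2\lesssim e\cL+\cL(e+\cL)$. Hence
$$e\lesssim\cL\ . \eqno(3.6)$$
All the constants are uniform in $\tht$ as stated. $\square$

\

\textbf{Proof of Theorem 2.2.} Here $T=\ve^{-1/3}$. Take the null set and the arcs $J_n$ from Lemma 4.3, and let $J$ be the first of them with length at most $1/T$. On the other circles, where $F=0$, choose any arcs of length $1/T$.

(a) By Lemma 4.3(a) and (3.2), both $\Lambda_f(J)$ and $\Lambda_f^*(T)$ equal $T^{\lb_j+o(1)}$. If all $\cD_jf$ vanish, they are at most $T^{o(1)}$. Since $\lb_j>0$, the assertion follows from (2.1).

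(b) Fix a linear space of representatives of $W(\cE)$ with compact supports in $\cE$, and let $\tht$ have unit norm. Lemmas 4.2 and 4.4 give (3.3), and therefore (3.6), with $\cL=\Lambda_f(J)+1/T$. Together with the first inequality in (2.1), this shows that
$$1+\|\nabla u\|_{L^2}\approx1+T\Lambda_f(J)\ .$$
Let $\Theta$ be a multivalued primitive of $\tht$. Then $U=\Theta-u-u'$, where $(L_0+\ve L_1)u'=\ve L_1\Theta$. The energy identity gives $\|\nabla u'\|_{L^2}\leq C$. Also $\|\nabla U\|_{L^2}\geq1/C$, because $dU$ represents a class of unit norm. Consequently
$$\mathbf D_\ve(\tht)\approx\ve\,(1+T\Lambda_f(J))^2\approx T^{-1}\left(|A_n\tht|^2+T^{-2}\right)\ ,$$
with the linear map $A_n$ of Lemma 4.3(b). The minimax principle finishes the proof, since all $\lb_j\geq-1$. $\square$

\

The next proof uses the fact behind the planar duality for conductivities \cite{Ke}: long paths with different mean directions must cross. In a thin slab of $\widehat M$ they can cross only near saddles.

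\

\textbf{Proof of Theorem 2.3.} Take nested sets $J_k$ occupying the fraction $2^{-k}$ of each circle, $0\leq k\leq k_*$, where $T\leq2^{k_*}<2T$. A first return segment of $J_k$, closed up inside $J_k$, will be called a loop of level $k$. Its length is $\lesssim2^k$. Its homology class is a vector $(z,z_3)\in\mathbb L$ with $z\in\R^2$ and $|z_3|\leq C2^{-k}$. By Lemma 4.5, the classes of any one level span $\R^3$.

Among the loops of all these levels choose two, $\gm_1$ and $\gm_2$, for which $|z^{(1)}\wedge z^{(2)}|$ is largest. Let their levels be $k_1\leq k_2$, and put
$$\Pi=\{c_1z^{(1)}+c_2z^{(2)}:|c_1|\leq1,\ |c_2|\leq1\}\ .$$
By maximality $\Pi$ contains the vectors $z$ of all the loops. In particular it contains a fixed disc around $0$, and so does $P_T$ for large $T$. From (3.2) we get
$$P_T\subset K^C\Pi\ ,\qquad\Pi\subset K^CP_T\ . \eqno(3.7)$$

Let $\Pi_*\subset\Pi$ be the symmetric convex hull of the vectors $z$ of level $k_*$. Three independent classes of this level have a determinant at least as large as the covolume of $\mathbb L$. Their third coordinates are $O(1/T)$. Hence
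$$\area(\Pi_*)\geq T/C\ . \eqno(3.8)$$
It remains to prove that
$$|z^{(1)}\wedge z^{(2)}|\lesssim T\ . \eqno(3.9)$$

Let $\rho=C2^{-k_1}$ bound the lengths of the arcs of $J_{k_1}$, and let $G=3\Pi\times[-3\rho,3\rho]$. The body $G$ contains the parallelepiped spanned by three independent classes of level $k_*$, so $G+\mathbb L=\R^3$. Some translate of $G$ contains at least $\operatorname{vol}(G)/C$ lattice points. A lattice shift moves this translate into any prescribed translate of $2G$. Thus
$$\text{every translate of $2G$ contains at least }\ \rho\,|z^{(1)}\wedge z^{(2)}|/C\ \text{ points of }\mathbb L\ . \eqno(3.10)$$

By (3.2) there is an integer $A$, $6\leq A\lesssim1$, such that $A\Pi$ contains the unit disc and all the horizontal displacements along $\gm_1$ and $\gm_2$. Let $x_i\in\widehat M$ be a lift of the initial point of $\gm_i$. Let $\widehat\gm_i$ be the lifted path that runs $10A$ times around $\gm_i$ before reaching $x_i$ and $10A$ times after it. Put $\dt=(10A+7)\rho$. If $2\dt$ exceeds the constant $\dt_0$ of Lemma 4.6, then $2^{k_1}\lesssim1$, so $|z^{(1)}|\lesssim1$ and (3.9) is clear. We therefore assume $2\dt\leq\dt_0$.

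Let $\xi\in\mathbb L$ satisfy $x_2+\xi-x_1\in2G$. The paths $\widehat\gm_1$ and $\widehat\gm_2+\xi$ lie in the horizontal slab of half-thickness $\dt$ centered at $x_1$. Use the coordinates $(c_1,c_2)$ with the origin at the projection of $x_1$. The first projection runs from $c_1=-10A$ to $c_1=10A$ inside $\{|c_2|\leq A\}$. The second runs from $c_2\leq-9A$ to $c_2\geq9A$ inside $\{|c_1|\leq2A\}$. Since $A\Pi$ contains the unit disc, the projections cross in the sense of Lemma 4.6. So some critical point $p$ of the height in this slab is near both paths.

Let $\mathcal C_i$ be the set of critical points near $\widehat\gm_i$ whose heights differ from that of $x_i$ by at most $2\dt$. We have shown that $\xi=p-(p-\xi)\in\mathcal C_1-\mathcal C_2$. By (3.10),
$$\rho\,|z^{(1)}\wedge z^{(2)}|\leq C\,\#\mathcal C_1\,\#\mathcal C_2\ .$$
A step of $\widehat\gm_i$ that passes near a point of $\mathcal C_i$ starts within $3\dt$ of $D$. Each step has bounded length, so it is near a bounded number of critical points. By (D1),
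$$\#\mathcal C_i\lesssim1+2^{k_i}\dt\lesssim2^{k_i-k_1}\ .$$
Hence $|z^{(1)}\wedge z^{(2)}|\lesssim2^{k_2}$, which is (3.9). $\square$

\

\textbf{Proof of Theorem 2.4.} Put $\ve=1/B$. The vector $(\partial_1E,\partial_2E)$ differs from $\mathbf f=(dp_1(b),dp_2(b))$ by a rotation, so we may define $\sm$ by means of $\mathbf f$. For a unit vector $\nu\in\R^2$ the function $f=\nu\cdot\mathbf f$ is admissible by Lemma 4.5, and its form $\tht$ is closed.

By (3.8) and (3.9), $\Pi\subset K^C\Pi_*$. Together with (3.7) this gives
$$\Lambda_f(J_{k_*})\approx\Lambda_f^*(T)\approx\max_{z\in P_T}\nu\cdot z\gtrsim1\ .$$
Since $\nu\cdot\sm\nu=Q(u^\ve,u^\ve)$, Theorem 2.1 shows that, uniformly in $\nu$,
$$\nu\cdot\sm\nu\approx T^{-2-2s}\Bigl(\max_{z\in P_T}\nu\cdot z\Bigr)^2\ .$$
By Theorem 2.3 the set $P_T$ is comparable to a rectangle with sides $\cL_1=\Delta(T)$ and $\cL_2=T/\Delta(T)$. This proves the formula for $\sm_\pm$.

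For the antisymmetric part choose the axes along the sides of this rectangle. Construct the functions $u,w,h,\chi$ from the proof of Theorem 2.1 for each of the two components of $\mathbf f$, and regard them as vectors. We need to show that $|\int\mathbf f\wedge u\,dm|\lesssim1$. By (3.3) and (3.4),
$$\int\mathbf f\wedge\chi\,dm=\int w\wedge(h+\ve L_1u)\,dm-\int h\wedge\chi\,dm\ .$$
By Lemma 4.2, (3.5) and (3.6), each term on the right is $\lesssim\cL_1\cL_2/T=1$. The definition of $w$ in Lemma 4.2 gives
$$\left|\int\mathbf f\wedge w\,dm-\int_IF\wedge w\,dx\right|\lesssim1\ ,$$
because the steps have bounded length and $\mathbf f$ has zero integral over closed orbits.

Suppose that $y\circ R-y=F+\mathsf k$ and $y'\circ R-y'=F+\mathsf k'$. The invariance of $dx$ implies
$$\int_IF\wedge(y'-y)\,dx=\int_I(y\circ R)\wedge(\mathsf k-\mathsf k')\,dx-\int_I\mathsf k\wedge(y'-y)\,dx\ .$$
If $y,y',n\mathsf k,n\mathsf k'$ take values in $K^CP_n$ for some $n\leq T$, the right side is $\lesssim\area(P_n)/n\lesssim1$. The functions $y_n=-n^{-1}\sum_{k<n}F_k$ satisfy the above relation with $\mathsf k=-F_n/n$, and $y_1=0$. We apply the estimate to consecutive terms of $y_1,y_2,y_4,\dots$ up to $n\in(T/2,T]$, and then to $y_n$ and $w|_I$. This gives $|\int_IF\wedge w\,dx|\lesssim1$ and completes the proof of (2.2).

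Finally, $\det\sm=\sm_+\sm_-+(\sm_{12}-\sm_{21})^2/4$, and the symmetric part of $\sm^{-1}$ has eigenvalues $\sm_\pm/\det\sm$. $\square$

\section{Auxiliary results needed in the proof of Theorems 2.1--2.4}

We keep the notation of Section 3. Let $\psi\geq0$ be a smooth even function with support in $[-1,1]$ and integral one, and let $\psi_\ell(x)=\ell^{-1}\psi(x/\ell)$.

For an admissible $f$, the form $\tht$ has a smooth primitive $\phi_i$ near each component $\Gamma_i$ of $\Gamma$. Outside a neighborhood of $\Gamma$ a step of the flow takes a bounded time. Hence $F$, $F'$ and $F''$ are bounded on $I\setminus D$. If $\tht$ is closed, Stokes' formula gives $F_n'=\tht(\partial_x)\circ R^n-\tht(\partial_x)$. In all cases
$$|F_n'|\lesssim T\beta\quad\text{for }n\lesssim T\ . \eqno(4.1)$$

\

\textbf{Lemma 4.1.} \textit{Let the flow be Diophantine. Suppose that $L_0u=f+h+\ve L_1y$ weakly, with $f$ admissible, and put
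$$e=T^{-s}\bigl(\|u\|_{(s)}+\|y\|_{(s)}\bigr)+T\|h\|_\infty+\beta\ ,$$
where $\beta$ is omitted if $f=0$.}

\textit{(a) We have $\Lambda_f(J)\lesssim e$.}

\textit{(b) If $f=0$, the function $\int_0^1u(S_tx)\,dt$ differs from a constant by $\lesssim e$ in $L^2$ on each circle.}

\

\textbf{Proof.} Let
$$v(x)=\int_0^1\Bigl(u(S_tx)-\int_0^tf(S_{t'}x)\,dt'\Bigr)dt\ ,\qquad V=v*\psi_\ell\ .$$
The coordinates $(x,t)$ are regular for $0\leq t\leq1$. Hence
$$\|v(\cdot+c)-v\|_{L^2(I)}\leq Ce\quad\text{for }|c|\leq\ell\ . \eqno(4.2)$$

Suppose that $n\leq K^3T$ and that $x,Rx,\dots,R^{n-1}x$ are at distance at least $2\ell$ from $D$. Their $\ell$-neighborhoods are disjoint by (D1). Let $r_n$ be the time of $n$ returns, and define a test function on the flow tube by
$$\Phi(S_t\xi)=\psi_\ell(\xi-x)\min\{t,\,1,\,r_n(\xi)+1-t\}\ ,\qquad0\leq t\leq r_n(\xi)+1\ .$$
On the tube $d\xi=\eta$. The second factor equals one except in the two end boxes, where its gradient is bounded. So $|\Phi|\leq C\ell^{-1}$ and $|\nabla\Phi|\leq C\ell^{-2}$, and $\|\Phi\|_{(s)}\lesssim T^{1+s}$. Integration along the orbits gives
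$$\int\Phi\,(L_0u-f)\,dm=V(R^nx)-V(x)-(F_n*\psi_\ell)(x)\ .$$
Using the equation, the identity $\ve T^{1+s}=T^{-s}$ and (4.1), we obtain
$$|V(R^nx)-V(x)-F_n(x)|\lesssim e\ . \eqno(4.3)$$

Let $|c|\leq\ell$. Move $x$ and $x+c$ in the free direction of $x$. By (4.1) and (4.3),
$$|V(x+c)-V(x)|\lesssim e+|V(R^{\pm n}x+c)-V(R^{\pm n}x)|\ ,\qquad1\leq n\leq N\ .$$
The $\ell$-neighborhoods of the points $R^{\pm n}x$ are disjoint. So the average of the last term over $n$ is at most $C(N\ell)^{-1}\|v(\cdot+c)-v\|_{L^1}\lesssim e$. Adding $\lesssim1$ such inequalities, we get
$$|V(x)-V(x')|\lesssim e\quad\text{for }|x-x'|\lesssim1/T\ . \eqno(4.4)$$

(a) Let $x\in J$ and $q=q(x)$, so that $q\leq K^3T$. At most one of the points $x,\dots,R^{q-1}x$ is within $8\ell$ of $D$. If there is one, shift $x$ by $2\ell$ in the direction that moves this point away from $D$. No iterate crosses $D$ during the shift, so $F_q$ changes by $\lesssim\beta$. For the shifted point, (4.3) and (4.4) give $|F_q|\lesssim e$.

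(b) Every point reaches $J$ in its free direction. By (4.3) and (4.4), the oscillation of $V$ on each circle is $\lesssim e$. By (4.2), $\|v-V\|_{L^2}\leq Ce$. $\square$

\

We next construct the function $w$. Let $D_i$ and $D_i^+$ be the points of $D$ and $D^+$ on the separatrices of $\Gamma_i$. The map $R$ takes the $3\ell$-neighborhood of $D_i$ onto that of $D_i^+$, preserving the distance to these sets. Consider the arcs of radius $3\ell$ centered at
$$R^{-k}\xi\ \ (\xi\in D_i)\ ,\qquad R^k\xi\ \ (\xi\in D_i^+)\ ,\qquad0\leq k\leq N\ . \eqno(4.5)$$
By (D1) they are disjoint, also for different $i$. Continue $\phi_i$ to these arcs as a solution of $L_0\phi_i=f$ along the thin strips around the separatrices. Then $\phi_i\circ R-\phi_i=F$ along the strips, and $|\phi_i'|\lesssim T\beta$ by (4.1).

\

\textbf{Lemma 4.2.} \textit{Let the flow be Diophantine, $f$ admissible and $\cL\geq\beta$. Let $\zeta$ be a measurable function on $I$, vanishing on $J$, such that}

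\textit{(i) $|\zeta\circ R^n-\zeta-F_n|\lesssim\cL$ for $0\leq n\leq N$;}

\textit{(ii) $|\zeta(x)-\zeta(x')|\lesssim\cL$ for $|x-x'|\leq\ell$;}

\textit{(iii) after adding a constant to each $\phi_i$, we have $|\zeta-\phi_i|\lesssim\cL$ within $3\ell$ of $D_i\cup D_i^+$.}

\textit{Then there is a Lipschitz function $w$ on $M$ with $L_0w=f+h$ and $|\nabla w|\lesssim T\cL$. Here $h$ has the form described after (3.3), and $|h|\lesssim\cL/T$. One can always take $\zeta=0$ and $\cL=\Lambda_f^*(T)+1$, and in that case $|w|\lesssim\cL$.}

\

\textbf{Proof.} For a function $y$ on $I$, call $y\circ R-y-F$ its defect. Put
$$\zeta_1=\dfrac1N\sum_{n=0}^{N-1}(\zeta\circ R^n-F_n)\ ,\qquad\zeta_2=\zeta_1*\psi_\ell\ .$$
The defect of $\zeta_1$ is $N^{-1}(\zeta\circ R^N-\zeta-F_N)$, which is $\lesssim\cL/T$. By (i) and (ii), $|\zeta_2-\zeta|\lesssim\cL$ and $|\zeta_2'|\lesssim T\cL$. At distance more than $\ell$ from $D$ the convolution commutes with $R$, and $|F*\psi_\ell-F|\leq C\ell^2\lesssim\cL/T$. So the defect of $\zeta_2$ is $\lesssim\cL/T$ there.

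Let $\psi^0$ be a smooth even function with values in $[0,1]$, equal to one on $[-2,2]$ and supported in $[-3,3]$. On the arc (4.5) with index $k$ and center $x_0$ put $\varphi(x)=(1-k/N)\psi^0((x-x_0)/\ell)$ and $\phi=\phi_i$. Elsewhere put $\varphi=0$. Then $|\varphi\circ R-\varphi|\leq1/N$. By (i) and (iii), $|\phi-\zeta_2|\lesssim\cL$ on all the arcs. The function $\zeta_3=\zeta_2+\varphi(\phi-\zeta_2)$ satisfies $|\zeta_3'|\lesssim T\cL$, and its defect is
$$\mathsf k=(1-\varphi\circ R)(\zeta_2\circ R-\zeta_2-F)+(\varphi\circ R-\varphi)(\phi-\zeta_2)\ .$$
Thus $|\mathsf k|\lesssim\cL/T$, and $\mathsf k=0$ within $2\ell$ of $D$. The mean of $\mathsf k$ on each circle is zero, since that of $F$ is.

On the ergodic components define
$$w(S_tx)=\zeta_3(x)+\int_0^tf(S_{t'}x)\,dt'+\min\{t,1\}\,\mathsf k(x)\ ,\qquad0\leq t\leq r(x)\ .$$
This function is continuous across $I$. Near $\Gamma_i$, and near its separatrices up to their first intersections with $I$, it coincides with $\phi_i$. The integral term has a bounded gradient, so $|\nabla w|\lesssim T\cL$.

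On an annulus of closed orbits both $\tht$ and $\eta=dH$ are exact. There we let $w$ be a primitive of $\tht$ plus a function of $H$, chosen so that $w=\phi_i$ near each end. By (ii) we have $|\zeta|\lesssim T\cL$. So the constants in (iii) are $\lesssim T\cL$, and $|\nabla w|\lesssim T\cL$ on the annulus too.

If $\zeta=0$ and $\cL=\Lambda_f^*(T)+1$, conditions (i)--(iii) hold without adding constants, and the construction gives $|w|\lesssim\cL$. $\square$

\

We recall the facts on interval exchanges that we need. Fix an irreducible permutation $\pi$ of $n_0$ symbols, and let $V_\pi\subset\R^{n_0}$ be the range of its intersection matrix, of dimension $2g$. The following hold for Lebesgue almost every vector $l$ of lengths.

(F1) For each $\kp>0$, the $k$-th iterate of a division point of the inverse map stays at distance at least $c_\kp(k+1)^{-1-\kp}$ from the division points of the map (\cite[Theorem 1.3]{Mar}).

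(F2) Zorich's induction (\cite{Z1}, \cite{Z2}) gives nested intervals $J_n$ with $|J_n|=e^{-\vartheta n+o(n)}$, $\vartheta>0$. The first return map to $J_n$ exchanges $n_0$ intervals, whose lengths form a vector $l_n$. The matrix $Z_n$ counting the passages of the towers of level $n$ through those of level $n-1$ has norm $e^{o(n)}$. For $A_n=Z_n\cdots Z_1$ we have $l=A_n^*l_n$. The induction is ergodic, so $A_{n'}A_n^{-1}$ has positive entries for some $n'=n+o(n)$.

(F3) The Oseledets theorem applies to $A_n$. Its exponents on $V_\pi$ are $\vartheta\lb_1,\dots,\vartheta\lb_{2g}$, which defines the numbers $\lb_j$, and the other exponents are zero. The numbers $\lb_j$ are non-zero and distinct (\cite{Fo}, \cite{AV}).

\

\textbf{Lemma 4.3.} \textit{Let $\eta$ be a Morse form whose class is outside a certain null set. Then the flow is Diophantine, and each $\Gamma_i$ adjacent to an ergodic component is a saddle, or a saddle with one loop. For every ergodic component there are nested arcs $J_n$, with $|J_n|=e^{-\vartheta n+o(n)}$, having the following properties.}

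\textit{(a) There are independent functionals $\cD_2,\dots,\cD_g$ such that $\Lambda_f(J_n)=|J_n|^{-\lb_j+o(1)}$ for $f$ and $j$ as in Theorem 2.2(a). If all $\cD_jf$ vanish, then $\Lambda_f(J_n)\leq e^{o(n)}$.}

\textit{(b) For $\tht$ in a fixed space of representatives of $W(\cE)$, identified with their vectors of periods,
$$\Lambda_f(J_n)=|A_n\tht|_\infty+O(|J_n|\,|\tht|)\ .$$
The singular values of $A_n$ on this space are $|J_n|^{-\lb_j+o(1)}$, $j=2,\dots,2g$.}

\

\textbf{Proof.} Exclude the classes that vanish on a non-zero element of $H_1(M,\Sigma;\mathbb Z)$. Then every saddle connection is a loop homologous to zero. A saddle with two loops is surrounded by closed orbits, which proves the assertion about $\Gamma_i$.

Cut the circle in $\cE$ at a point of $D$. The map $R$ becomes an exchange of intervals, with an irreducible permutation $\pi$. Close up one step from each interval inside the cut circle. The resulting loops $\gm_1,\dots,\gm_{n_0}$ form a basis of $H_1(\cE)$, and their intersection matrix is that of $\pi$. The boundary curves of $\cE$ are homologous to zero in $M$. So, by Poincar\'e duality, the periods over the $\gm_j$ identify the classes of closed forms supported in $\cE$ with $V_\pi$.

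The length of the $j$-th interval is the integral of $\eta$ over a path that crosses the strip above this interval and follows its sides to $\Sigma$. These paths are dual to the loops $\gm_j$, so they are independent in $H_1(M,\Sigma;\mathbb Z)$. There are countably many choices of $\pi$ and of such independent classes. Hence (F1)--(F3) hold for all components, outside a null set of classes of $\eta$.

By (F1), the orbit of a point of $D^+$ needs at least $\rho^{-1+\kp}$ steps to come within $2\rho$ of $D$. Between two consecutive visits to the $\rho$-neighborhood of $D$, any orbit is accompanied within distance $\rho$ by the orbit of a point of $D^+$. This gives the first half of (D1).

Next suppose that $|R^kx-x|\leq\rho$. Consider the maximal arc around $x$ whose first $k$ images, starting with itself, avoid $D$. If its length is at most $\rho$, the orbit of $x$ visits the $\rho$-neighborhood of $D$ twice within $k$ steps. Otherwise $R^k$ moves one of its ends into the arc, by at most $\rho$. Then an orbit from $D^+$ comes within $\rho$ of $D$ in fewer than $k$ steps. This gives the second half of (D1).

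An arc of length $3|J_n|$ contains a floor of a tower of level $n$. By (F2), every tower of level $n'$ passes through this floor. The heights of level $n'$ are at most $e^{\vartheta n+o(n)}$, and (D2) follows.

(a) We use the correction argument of \cite{MMY} and \cite{Bu}; the functionals obtained play the role of Forni's invariant distributions. Let $\tau_n\in\R^{n_0}$ consist of the first return sums of $F$ at the midpoints of the intervals of level $n$. Since $F'$ is bounded and the floors of a tower are disjoint, each of these sums has bounded oscillation on its interval. Therefore
$$\Lambda_f(J_n)=|\tau_n|_\infty+O(1)\ ,\qquad\tau_n=Z_n\tau_{n-1}+\omega_n\ ,\qquad|\omega_n|\leq e^{o(n)}\ .$$
Put $\omega_0=\tau_0$. Write $\omega_k=\omega_k^++\omega_k^-$ according to an Oseledets splitting into positive and non-positive exponents, and let $\tau=\sum_kA_k^{-1}\omega_k^+$. Then
$$\tau_n-A_n\tau=\sum_{k\leq n}A_nA_k^{-1}\omega_k^--\sum_{k>n}A_nA_k^{-1}\omega_k^+\ .$$
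By (F3) the terms of the first sum are at most $e^{o(n)}$, and those of the second are at most $e^{-c(k-n)+o(k)}$. So $|\tau_n-A_n\tau|\leq e^{o(n)}$.

Let $\cD_1f,\dots,\cD_gf$ be the coordinates of $\tau$ in an Oseledets basis. The identity $l\cdot y=l_n\cdot A_ny$ shows that the hyperplane of vectors $y$ with exponent less than $\vartheta$ is $l^\perp$. Also
$$l\cdot\tau=\lim_nl_n\cdot\tau_n=\int_\cE f\,dm=0\ .$$
Hence $\cD_1f=0$, and the asserted growth follows.

(b) Let $\tht$ be closed, with the vector of periods $y$, and let $\Theta$ be its primitive on the cut circle. On the $j$-th interval $F=y_j+\Theta\circ R-\Theta$. So the first return sums of level $n$ are $(A_ny)_j+O(|J_n|\,|\tht|)$. The space $W(\cE)$ corresponds to $V_\pi\cap l^\perp$, on which the exponents are $\vartheta\lb_2,\dots,\vartheta\lb_{2g}$. This proves (b). It also shows that $\cD_2,\dots,\cD_g$ are independent. $\square$

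\

\textbf{Lemma 4.4.} \textit{In the setting of Lemma 4.3(b), a function $\zeta$ as in Lemma 4.2 exists with $\cL=\Lambda_f(J)+1/T$.}

\

\textbf{Proof.} Put $\zeta(x)=F_k(R^{-k}x)$, where $k\geq0$ is the least integer with $R^{-k}x\in J$. The defect of $\zeta$ is zero unless $Rx\in J$, and then it is at most $\Lambda_f(J)$ in absolute value. By (D1), condition (i) holds, even for $n\leq K^3T$.

If $|x-x'|\leq\ell$, move both points in the free direction of $x$ until $x$ is in the middle third of $J$. There $\zeta$ vanishes at both points. Now (i) and (4.1), with $\beta=1/T$, give (ii).

For a saddle, or a saddle with one loop, the one-sided neighborhoods of the points of $D_i\cup D_i^+$ form a single cycle. Two consecutive ones are either adjacent on $I$ or mapped one onto the other by $R$. On these neighborhoods $|\phi_i'|\leq C$, and $\phi_i\circ R-\phi_i=F$ near $D_i$. By (i) and (ii), the oscillation of $\zeta-\phi_i$ on their union is $\lesssim\cL$. This is (iii). $\square$

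\

\textbf{Lemma 4.5.} \textit{For a chaotic Diophantine section, the classes of the first return loops of any $J$ span $\R^3$, and the functions $dp_1(b)$, $dp_2(b)$ are admissible.}

\

\textbf{Proof.} A closed curve tangent to the horizontal planes has a horizontal class in $\mathbb L$, which must be zero. So closed orbits and components of $\Gamma$ lift to compact sets, and $dp_1$, $dp_2$ have no periods on them.

An orbit lying in no strip therefore belongs to an ergodic component. It stays at a bounded distance from the span of the classes of the first return loops. If this span were proper, it would lie in a lattice plane, which is not horizontal. The orbit would then lie in a strip. This proves the first assertion.

It remains to show that $\int_\cE dp_j\wedge dp_3=0$ for every ergodic component $\cE$. The boundary of $\cE$ is a cycle in $\Gamma$. It bounds an integer combination of bounded faces of the planar graphs obtained by lifting the $\Gamma_i$. Subtracting this horizontal chain from $\cE$, we get a $2$-cycle $Y$ in $\R^3/\mathbb L$.

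A lifted orbit of an ergodic component is unbounded, since it meets the lift of $I$ at infinitely many points, and these are discrete in its plane. It does not meet the lift of $\Gamma$, so it avoids the closed bounded faces. Consequently any loop in any ergodic component, pushed slightly off $M$ along the normal, is disjoint from $Y$. Such loops span $\R^3$, so $Y$ is homologous to zero. Since $dp_3$ vanishes on the faces,
$$\int_\cE dp_j\wedge dp_3=\int_Ydp_j\wedge dp_3=0\ .\qquad\square$$

\

Fix $r_0<1/12$ so small that the balls of radius $12r_0$ around the critical points of $p_3|_{\widehat M}$ are disjoint, avoid the lift of $I$, and meet $\widehat M$ inside standard neighborhoods of these points. A path is \textit{near} a critical point if it meets the corresponding ball. For small $\dt$, a step of an orbit that is near a critical point, and differs from it in height by at most $3\dt$, starts within $3\dt$ of $D$. Indeed, traced backward, it follows $\Gamma$ and then an incoming separatrix. We take the constant $\dt_0$ below so small that this holds for $\dt\leq\dt_0$.

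We say that two planar paths \textit{cross} if the following is true. Whenever two curves lie in their respective $1$-neighborhoods and have ends within distance $1$ of their respective ends, these curves intersect, and neither contains an end of the other.

\

\textbf{Lemma 4.6.} \textit{There is $\dt_0>0$ with the following property. Let two piecewise smooth paths on $\widehat M$ lie in a closed horizontal slab of thickness at most $\dt_0$, and let their projections cross. Then both are near one critical point belonging to the slab.}

\

\textbf{Proof.} The gradient of $p_3|_{\widehat M}$ is bounded away from zero outside any fixed neighborhood of the critical points. So we can choose $\dt_0\leq r_0$ such that every piece of a gradient line inside such a slab has diameter at most $r_0$.

Take a point of one of the paths at distance at least $2r_0$ from the critical points in the slab. Its gradient line reaches the middle plane of the slab, and the point of arrival depends continuously on it. Push all such parts of the paths to the middle plane, and replace the remaining parts by straight segments. We get two planar curves within distance $6r_0$ of the paths. They lie in the union of the middle section of $\widehat M$ and the discs of radius $4r_0$ centered at the projections of the critical points of the slab. Outside these discs the section is a one-dimensional manifold.

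Choose in each curve a simple arc with the same ends. The two arcs intersect, and not at their ends. Let $p$ be the first point of the first arc that lies on the second. If $p$ were outside the closed discs, each arc would contain a whole neighborhood of $p$ in the section, and $p$ would not be first. So $p$ lies in one of the discs. The corresponding critical point is within $11r_0$ of both paths. $\square$

\end{document}
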